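\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[bottom=3cm, top=3cm, left=3.5cm, right=3.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lift}[1]{\overline{#1}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\dm}{\,d\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Analytic hypoellipticity and the zero locus of a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

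\begin{document}

\begin{abstract}
We prove that the sub-Laplacian on the sub-Riemannian lift of a real-analytic magnetic field on a surface is analytic hypoelliptic if and only if the zeros of the field are isolated, that is, if and only if the lift has no non-constant abnormal curve. The condition is necessary by a theorem of Christ. Its sufficiency, for zeros of arbitrary order and structure, settles Treves' conjecture for three-dimensional rank-two sub-Riemannian manifolds with a transversal symmetry.

We deduce this from a result valid for every analytic magnetic field, including those that change sign: the analytic singularities of a solution can never be confined to a fiber of the lift.

The main step is an analytic continuation of magnetic Green functions with respect to the charge. It is obtained by cutting the surface along finitely many curves and letting the pieces slide along the cuts.
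\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A magnetic field on a surface determines a three-dimensional sub-Riemannian manifold, whose abnormal curves lie over the zeros of the field. Montgomery used this observation to produce an abnormal length-minimizer \cite{Mon94}, and then to show that such curves are visible in the spectrum of the sub-Laplacian \cite{Mon95}. Barilari, Bossio and Franceschi \cite{BBF} extended the construction to contact base manifolds, with the aim of reading the properties of the lifted structure from the field. Here we carry out this program, over surfaces, for the analytic regularity of the sub-Laplacian.

All data are real-analytic. Let $(N,g)$ be a connected Riemannian surface with a positive density $\mu$, and let $\beta=dA$ be a magnetic field with zero locus $\mathcal Z$. If $X_1,X_2$ is a local orthonormal frame, the lifted structure on $\lift N=N\times\R$ and its sub-Laplacian are given by
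\[
Y_i=X_i+A(X_i)\p_w,\qquad \Delta=\sum_{i=1}^2\big(Y_i^2+\mathrm{div}_\mu(X_i)Y_i\big).
\]
Locally, every three-dimensional rank-two structure with an infinitesimal isometry transversal to the distribution has this form. If $\beta\not\equiv0$, the structure is bracket generating and it is contact outside $\mathcal Z\times\R$. Its non-constant abnormal curves are the non-constant horizontal curves contained in $\mathcal Z\times\R$, see \cite[Section~4.4]{ABB}.

By H\"ormander's theorem \cite{Ho67}, $u$ is smooth on any open set where $\Delta u$ is smooth. The operator is \emph{analytic hypoelliptic} if the same holds with ``analytic'' in place of ``smooth''. The two simplest fields on the Euclidean plane behave differently. The field $dz_1\wedge dz_2$ lifts to the Heisenberg group, where $\Delta$ is analytic hypoelliptic. The field $z_1\,dz_1\wedge dz_2$ lifts to the Martinet structure, where it is not \cite{PR,He}.

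\subsection{Abnormal curves and analytic hypoellipticity}
After the first counterexample of Baouendi and Goulaouic \cite{BG}, Treves \cite{Tr78} and Tartakoff \cite{Ta} proved analytic hypoellipticity in a non-degenerate case which includes contact structures. Treves later conjectured \cite{Tr99} that a sum of squares is analytic hypoelliptic if and only if all of its \emph{Poisson strata} are symplectic. These strata partition the characteristic set into analytic manifolds on which the rank of the symplectic form and the length of the first non-zero bracket are constant. Albano, Bove and Mughetti \cite{ABM} disproved the sufficiency in dimension four, with an operator that is invariant under translations in two variables. We refer to \cite{BM} for a survey.

For a magnetic lift, the conjecture says that $\Delta$ is analytic hypoelliptic exactly when $\mathcal Z$ is discrete. Christ \cite{Ch} proved that this condition is necessary. Positive results at degenerate points have been obtained under homogeneity or rotational symmetry assumptions, see \cite{GS,DT}. To our knowledge, the case of a general isolated zero has remained open. Our first result settles it.

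\begin{theorem}\label{t:main}
Let $\beta\not\equiv0$ be an analytic magnetic field on $N$. The following are equivalent:
\begin{itemize}
\item[(a)] the sub-Laplacian $\Delta$ is analytic hypoelliptic on $\lift N$;
\item[(b)] the zeros of $\beta$ are isolated;
\item[(c)] every abnormal curve of the lifted structure is constant.
\end{itemize}
\end{theorem}

The new implication is (b) $\Rightarrow$ (a). Notice that neither the metric nor the step plays any role. For the horizontal magnetic fields on contact three-manifolds introduced in \cite{BBF}, a non-constant abnormal curve lies over every point where the field is non-zero \cite[Theorem~2]{BBF}. Among the rank-two lifts considered there, those of surfaces are therefore the only ones for which (c) can hold.

\subsection{On the analytic singular support}
Theorem~\ref{t:main} follows from a statement with no assumption on the zero locus. In it we also allow vertical vector fields to be added to the frame.

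\begin{theorem}\label{t:fiber}
Let $\beta$ be an analytic magnetic field and let $V$ be a finite sum of squares of analytic functions on $N$, with $\beta$ and $V$ not both identically zero. Let $p\in N$, let $U\subset\lift N$ be open, and let $u$ be a distribution such that $(\Delta+V\p_w^2)u$ is analytic in $U$. If $u$ is analytic in $U\setminus(\{p\}\times\R)$, then $u$ is analytic in $U$.
\end{theorem}

Such a statement cannot be expected without the invariance in $w$. Indeed, M\'etivier's operator $\p_z^2+z^2\p_w^2+(w\p_w)^2$ on $\R^2$ is elliptic outside one point and is not analytic hypoelliptic \cite{Me}.

Theorem~\ref{t:fiber} gives the sufficiency part of Treves' conjecture for all three-dimensional sub-Laplacians with a transversal symmetry, including those of varying rank.

\begin{corollary}\label{c:treves}
Let $Z_1,\dots,Z_k$ be bracket generating analytic vector fields on $\lift N$ which commute with $\p_w$ and whose projections span $TN$. If all the Poisson strata are symplectic, then $\sum_jZ_j^*Z_j$, with adjoints taken with respect to $\mu\otimes dw$, is analytic hypoelliptic.
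\end{corollary}

For operators with a single two-dimensional stratum, a positive statement is announced in Section~2 of the arXiv version of \cite{ABM}. A lift with degenerate points, as in Theorem~\ref{t:main}, has strata of two different dimensions.

\subsection{Analytic continuation in the charge}
The Fourier transform in $w$ turns $\Delta$ into a family of magnetic Laplacians indexed by the charge. We have to continue their Green functions to complex charges, in a sector of fixed opening.

When $\beta$ is quasi-homogeneous, a change of charge can be traded for a dilation, and one can use complex scaling as in \cite{AC}. The natural substitute for a dilation is the flow of a Lipschitz \emph{Liouville field}, namely a vector field $\Lambda$ with $\mathcal L_\Lambda\beta=\beta$. The difficulty is that $\beta$ may almost vanish along several mutually tangent curves. The cusps between these curves then have to be dilated at different speeds, see Example~\ref{ex:valleys}.

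We therefore cut a neighborhood of the point into regions, using Puiseux expansions in the spirit of \cite{PS}, and we dilate each region separately. The regions slip against each other along the cuts. The key fact is that a slip is an analytic perturbation of the magnetic Laplacian, \emph{uniformly in the charge}. The reason is that, along a cut, the states on the two sides have frequencies of opposite signs. Hence the slip can be undone by Fourier multipliers that are almost constant on the relevant frequencies. This may be compared with the deformations of microlocal weights in \cite{Sj83,GS}. Finally, Bernstein's theorem on separately analytic functions allows us to treat one slip at a time.

\subsection{Structure of the paper}
Section~\ref{s:prel} fixes the local setting and states the results we use. Section~\ref{s:geom} constructs the regions and their Liouville fields. Section~\ref{s:charge} studies slips and continues the Green function in the charge. The results above are proved in Section~\ref{s:proofs}, and Section~\ref{s:ex} contains examples.

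\section{Preliminaries}\label{s:prel}

\subsection{The local setting}
Choose analytic isothermal coordinates $z=(z_1,z_2)$ centered at $p$, and a gauge with $A(0)=0$. Up to a positive analytic factor, which we also absorb in $V$, the operator $\Delta+V\p_w^2$ is
\begin{equation}\label{eq:L}
L=\sum_{k=1}^2(\p_k+A_k\p_w)\,\varrho\,(\p_k+A_k\p_w)+V\p_w^2,
\end{equation}
where $\varrho(z)>0$ is analytic. We have $L(e^{-i\sigma w}f(z))=-e^{-i\sigma w}H_\sigma f$, where
\[
H_\sigma=-\sum_{k=1}^2(\p_k-i\sigma A_k)\,\varrho\,(\p_k-i\sigma A_k)+\sigma^2V .
\]
We write $D_r=\{|z|<r\}$. For $\sigma\in\R$ and $\Omega$ an open subset of a fixed small disc, $G^\Omega_\sigma(z,z')$ denotes the Dirichlet Green function of $H_\sigma$ on $\Omega$. It is Hermitian symmetric. By the diamagnetic inequality and domain monotonicity,
\begin{equation}\label{eq:dia}
|G^\Omega_\sigma(z,z')|\le C\big(1+\big|\log|z-z'|\big|\big),
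\end{equation}
with $C$ independent of $\sigma$ and $\Omega$.

Let $L'$ be the operator \eqref{eq:L} in the variables $(z',w)$, with $A$ replaced by $-A$. With one more real variable $\tau$, the operator $\mathcal E=L+L'+\p_w^2+\p_\tau^2$ is elliptic on an open subset of $\R^6$. It is independent of $\sigma$, and
\begin{equation}\label{eq:E}
\mathcal E\big(e^{-i\sigma(w+i\tau)}G^\Omega_\sigma(z,z')\big)=-2\,\delta(z-z')\,e^{-i\sigma(w+i\tau)}.
\end{equation}

\subsection{Known results}\label{s:known}
Let $X,Y$ be pointwise independent real analytic vector fields on an open subset of $\R^3$.
\begin{itemize}
\item[(R1)] If $X,Y,[X,Y]$ are everywhere independent, then $X^2+Y^2$ is analytic hypoelliptic \cite{Tr78,Ta}.
\item[(R2)] If there is a non-constant curve tangent to $\mathrm{span}\{X,Y\}$ along which $X,Y,[X,Y]$ are dependent, then $X^2+Y^2$ is not analytic hypoelliptic \cite{Ch}.
\end{itemize}
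When $V=0$, both results apply to $\varrho L=\sum_k(\varrho(\p_k+A_k\p_w))^2$.

Next, let $U$ solve a homogeneous second order equation in divergence form on a ball $B$, with real, uniformly elliptic, analytic coefficients. Let $B''\subset B'\Subset B$ be balls. In the following two statements, the constants depend only on the balls and on the ellipticity and analyticity bounds of the coefficients.
\begin{itemize}
\item[(R3)] $U$ extends holomorphically to a fixed complex neighborhood of $\lift{B'}$, where it is bounded by $C\|U\|_{L^2(B)}$ \cite{MN}.
\item[(R4)] $\|U\|_{L^2(B')}\le C\|U\|_{L^2(B'')}^\alpha\|U\|_{L^2(B)}^{1-\alpha}$ for some $\alpha\in(0,1)$ \cite{ARRV}.
\end{itemize}
Both apply to $\mathcal E$ on balls of radius comparable to $\eps$, after rescaling, uniformly as $\eps\to0$.

Finally, we use the analytic wave front set $WF_a$.
\begin{itemize}
\item[(R5)] If $Lu=0$, then $WF_a(u)$ is contained in the characteristic set of $L$ \cite[Theorem~8.6.1]{Ho}. A covector lies outside $WF_a(u)$ if and only if the Gaussian (FBI) transform of $u$ decays exponentially near it \cite{Sj82}.
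\end{itemize}

\subsection{Separate analyticity}
The following lemma is due to Bernstein, see \cite{Si}. We recall the proof because we need the bound.

\begin{lemma}\label{l:bern}
Let $I$ be a compact interval and let $F:I^n\to\C$. Suppose that in each variable, for all fixed real values of the others, $F$ extends holomorphically to a fixed complex neighborhood $\mathcal N$ of $I$, with $|F|\le M$ there. Then $F$ extends holomorphically to a complex neighborhood of $I^n$, with $|F|\le CM$. This neighborhood and $C$ depend only on $n$, $I$ and $\mathcal N$.
\end{lemma}

\begin{proof}
We may take $I=[-1,1]$. By Cauchy's estimates $F$ is Lipschitz. Choose $R>1$ such that $\mathcal N$ contains the closed Bernstein ellipse of parameter $R$. The Chebyshev coefficients of $F$ satisfy $|c_k|\le2^nM\min_jR^{-k_j}\le2^nMR^{-|k|/n}$. Hence the Chebyshev series converges, with the stated bound, on the product of the ellipses of parameter $R^{1/2n}$.
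\end{proof}

\section{The magnetic field near a point}\label{s:geom}

From here until Proposition~\ref{p:green} we assume $\beta\not\equiv0$. If $V\equiv0$, all references to $V$ are to be omitted.

\subsection{Regions and bands}
Use polar coordinates $z=re^{i\varphi}$, with $r=r_0x^\nu$. The integer $\nu$ and the small number $r_0$ are chosen below. Write
\[
\beta=b(x,\varphi)\,\frac{dx}{x}\wedge d\varphi,\qquad b=x^M\big(b_0(\varphi)+O(x)\big),\qquad b_0\not\equiv0,\quad M\ge1 .
\]
Fix a non-empty finite set of \emph{special directions} containing the zeros of $b_0$ and those of the lowest order homogeneous part of $V$.

Let $\varphi_*$ be a special direction. By the theorems of Weierstrass and Puiseux, for a suitable $\nu$, each of $b$ and $V$ is near $(0,\varphi_*)$ the product of a power of $x$, a non-vanishing analytic function, and factors of the form
\begin{equation}\label{eq:factors}
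\varphi-\alpha(x)\qquad\text{or}\qquad(\varphi-\alpha(x))^2+\tilde\alpha(x)^2 .
\end{equation}
Here $\alpha,\tilde\alpha$ are real-analytic, $\alpha(0)=\varphi_*$ and $\tilde\alpha(0)=0$. Set
\[
a_*(x,\varphi)=\int_{\varphi_*}^{\varphi}b(x,\varphi')\,d\varphi' .
\]
The \emph{levels} at $\varphi_*$ are the functions $a_*(x,\alpha(x))$, where $\alpha$ ranges over the curves in \eqref{eq:factors} and the constant $\varphi_*$. They are $o(x^M)$. We order the distinct ones as $\lambda_0<\dots<\lambda_K$ for small $x>0$. The \emph{cuts} at $\varphi_*$ are all the real branches $\varphi=\gamma(x)$, with $\gamma(0)=\varphi_*$, of the equations $a_*=\lambda_m$. After increasing $\nu$ they are analytic in $x$. They include all the curves $\alpha$.

Order the cuts of all the special directions as $\gamma_0<\dots<\gamma_J=\gamma_0+2\pi$. Only finitely many analytic functions of $x$ are involved in this section. We take $r_0$ so small that the factorizations are valid for $|x|\le2$, and that each of these functions, and each difference of two cuts, is either zero or a power of $x$ times a holomorphic function without zeros in $|x|\le2$. Put
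\[
\ell_j=\gamma_j-\gamma_{j-1},\qquad\Pi_j(x,y)=r_0x^\nu e^{i(\gamma_{j-1}(x)+y\ell_j(x))},\qquad (x,y)\in(0,2)\times[0,1].
\]
The \emph{region} $R_j$ is a copy of $(0,1)\times[0,1]$, and its \emph{sides} are $y=0$ and $y=1$. It is \emph{thin} if $\ell_j(0)=0$ and \emph{wide} otherwise. The thin regions lie at the special directions, and there is one wide region between any two consecutive special directions. We number the regions so that $R_1$ is wide.

The function $b$ has no zeros between two consecutive cuts. Hence, across a thin region at $\varphi_*$, the function $a_*$ is strictly monotone and runs between two consecutive levels $\lambda_{m-1}$ and $\lambda_m$. We say that the region belongs to the \emph{band} $m\in\{1,\dots,K\}$. In a wide region adjacent to $\varphi_*$, the function $|a_*|$ reaches size $x^M$ monotonically, without crossing a level. So $a_*$ either increases from $\lambda_K$ or decreases from $\lambda_0$. We assign this end of the wide region to the band $K+1$ or $0$, respectively.

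\subsection{Tame functions}
For $(x_0,y_0)\in(0,\frac32]\times(0,1)$ and $\delta>0$, consider the polydisc
\begin{equation}\label{eq:poly}
|x-x_0|<\delta x_0,\qquad|y-y_0|<\delta y_0(1-y_0).
\end{equation}

\begin{definition}
A function $f(x,y)$ is \emph{admissible} if, for some $\delta$ and $C$, it extends holomorphically to each polydisc \eqref{eq:poly} with $|f|\le C$. A positive function is \emph{tame} if the same holds with the bound $|f|\le Cf(x_0,y_0)$.
\end{definition}

By the Schwarz lemma, a tame function satisfies $|f/f(x_0,y_0)-1|\le\frac12$ after decreasing $\delta$. Hence sums, products and real powers of tame functions are tame. Moreover, $x\p_x\log f$ is admissible if $f$ is tame, and bounded tame functions are admissible.

On $R_j$ write $\Pi_j^*\beta=\pm b_j\frac{dx}{x}\wedge dy$, with $b_j=\ell_j|b|$, and set
\[
S_j(x)=\int_0^1b_j\,dy,\qquad\Phi_j(x)=\int_0^xS_j(x')\frac{dx'}{x'},\qquad t_j(x,y)=\frac1{S_j(x)}\int_0^yb_j\,dy' .
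\]
Then $\Pi_j^*\beta=\pm d\Phi_j\wedge dt_j$. The function $\kappa_j=\Phi_j/S_j$ is analytic and positive on $[0,2]$. For a thin region of the band $m$ we have $S_j=\lambda_m-\lambda_{m-1}$, so $\kappa_j$ depends only on the band. Also $b_j\le Cx^M$ on every region, and $b_j\ge cx^M$ on the part $\frac13\le y\le\frac23$ of a wide region. Finally, set
\[
d\mathfrak m=\ell_j\frac{dx}{x}dy,\qquad e_1=x\p_x,\qquad e_2=\ell_j^{-1}\p_y,
\]
and define $V_j$ by $\Pi_j^*(V\,dz)=V_j\dm$.

\begin{lemma}\label{l:tame}
The functions $b_j$, $V_j$, $S_j$, $t=t_j$ and $1-t$ are tame. The functions
\[
\p_yt,\qquad\frac{t(1-t)}{y(1-y)\p_yt},\qquad\frac{x\p_xt}{t(1-t)}
\]
are admissible.
\end{lemma}

\begin{proof}
For each curve $\alpha$ in \eqref{eq:factors} we have on $R_j$
\[
\varphi-\alpha=(1-y)(\gamma_{j-1}-\alpha)+y(\gamma_j-\alpha).
\]
Since $\alpha$ is a cut, the two terms have the same sign, or one of them is zero. Thus $|\varphi-\alpha|$ is tame, and so are $b_j$ and $V_j$. The same formula shows that
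\begin{equation}\label{eq:mono}
b_j(x,y')\le Cb_j(x,y)\qquad\text{if $y$ lies between $y'$ and $\tfrac12$}.
\end{equation}

We have $\int_0^yb_j\,dy'=y\int_0^1b_j(x,\eta y)\,d\eta$, and $(x,y)\mapsto(x,\eta y)$ maps the polydisc at $(x_0,y_0)$ into the one at $(x_0,\eta y_0)$. Hence this integral is tame, and by symmetry so is $\int_y^1b_j\,dy'$. This gives the tameness of $S_j$, $t$ and $1-t$.

By \eqref{eq:mono} and tameness, $b_j\le Cb_j(x,\frac12)\le C'S_j$. So $\p_yt=b_j/S_j$ is bounded. By \eqref{eq:mono} again, $t\le Cy\,\p_yt$ for $y\le\frac12$, and $1-t\le C(1-y)\p_yt$ for $y\ge\frac12$. The first two functions in the statement are therefore tame and bounded. The third is $x\p_x\log\frac{t}{1-t}$.
\end{proof}

\subsection{Liouville fields}
Fix an integer $n_0\ge1$ such that all the functions $x^{n_0}/\ell_j$ are bounded. Put $n=n_0$ on thin regions and $n=0$ on wide regions. Let $P(t)=t(1-t)(1-2t)$, so that $P(0)=P(1)=0$ and $P'(0)=P'(1)=1$. Dropping the index $j$ from $\Phi,t,\kappa$, define a vector field $\Lambda_j$ by
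\begin{equation}\label{eq:Lambda}
\Lambda_j\Phi=\Phi\,\big(1-x^nP'(t)\big),\qquad\Lambda_jt=P(t)\,\frac{d(x^n\Phi)}{d\Phi}=P(t)\,x^n(1+n\kappa).
\end{equation}
Its divergence in the coordinates $(\Phi,t)$ is $1$. Hence the one-form $A_j=\iota_{\Lambda_j}\Pi_j^*\beta$ satisfies
\[
dA_j=\Pi_j^*\beta,\qquad\mathcal L_{\Lambda_j}A_j=A_j .
\]
For $x>0$, the function $b_j$ is a product of powers of $y$ and $1-y$ and of a positive analytic function. It follows that $\Lambda_j$ is analytic up to the sides and tangent to them. In particular $A_j$ pulls back to zero on the sides.

On the sides of a wide region, $\Lambda_j$ vanishes. On both sides of a thin region of the band $m$, it equals
\[
v_m=x\,\kappa(x)(1-x^{n_0})\p_x .
\]
This field depends only on the band. It is analytic on $[0,1]$, positive on $(0,1)$, and has simple zeros at $0$ and $1$. We denote by $\phi_m^s$ the flow of $v_m$, and by $\psi_j^\theta$ the flow of $\Lambda_j$.

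\begin{lemma}\label{l:flow}
There is $\theta_0>0$ such that, for $x_0\le1$, the map $\psi_j^\theta$ is holomorphic in $(\theta,x,y)$ for $|\theta|<\theta_0$ and $(x,y)$ in a polydisc \eqref{eq:poly} with a smaller fixed $\delta$. It takes values in the original polydisc. In the frame $e_1,e_2$, its differential is $I+O(\theta)$, uniformly in $(x_0,y_0)$.
\end{lemma}

\begin{proof}
Write $\Lambda_j=\xi_1e_1+\xi_2\p_y$. Then
\[
\xi_1=\kappa\,\big(1-x^nP'(t)\big),\qquad\xi_2=\frac{P(t)x^n(1+n\kappa)-\xi_1\,x\p_xt}{\p_yt}.
\]
By Lemma~\ref{l:tame}, $\xi_1$ and $\xi_2/(y(1-y))$ are admissible. So $\Lambda_j$ is uniformly bounded when the polydiscs are rescaled to unit size, which proves the first two claims. Next,
\[
[e_1,\Lambda_j]=(e_1\xi_1)\,e_1+\ell_j(e_1\xi_2)\,e_2,\qquad
[e_2,\Lambda_j]=\frac{\p_y\xi_1}{\ell_j}\,e_1+\Big(\p_y\xi_2+\xi_1\frac{x\ell_j'}{\ell_j}\Big)e_2 .
\]
We have $\p_y\xi_1=-\kappa x^nP''(t)\p_yt$, and $x^n/\ell_j$ is bounded. Together with Cauchy's estimates, this shows that all four coefficients are admissible. The last claim follows from the variational equation.
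\end{proof}

The components of the closed form $\Pi_j^*A-A_j$ in the coframe $(dx/x,dy)$ are $O(x)$. Let $h_j$ be its primitive which tends to $0$ as $x\to0$. Along a side, $h_j$ is the integral of $A$ from the origin. Hence the $h_j$ define a continuous, piecewise smooth function $h$ near the origin, and $h=O(|z|)$.

\section{Analytic continuation in the charge}\label{s:charge}

Fix $q\ge1$. In this section all constants are independent of $q$.

\subsection{The glued problem}
For a function $f_j$ on $R_j$, let $\nabla=d-iqA_j$, and put
\[
\nabla_1f_j=\nabla_{e_1}f_j,\qquad\nabla_2f_j=\nabla_{e_2}f_j,\qquad\nabla_0f_j=qV_j^{1/2}f_j .
\]
For $f=(f_1,\dots,f_J)$, set
\[
E(f)=\sum_j\int_{R_j}\sum_{k=0}^2|\nabla_kf_j|^2\dm .
\]

At each special direction, we attach to each band $m\in\{1,\dots,K\}$ two small real parameters $s_m^-$ and $s_m^+$, called \emph{slips}. We write $\s$ for the collection of all of them. The \emph{shifted trace} of $f_j$ on a side of a thin region of the band $m$ is its trace composed with $\phi_m^{-s}$. Here $s=s_m^-$ if the side has level $\lambda_{m-1}$, and $s=s_m^+$ if it has level $\lambda_m$. On the sides of a wide region, the shifted trace is the ordinary trace.

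\begin{definition}
The space $\mathcal H_\s$ is the completion, for the norm $E^{1/2}$, of the families $f$ such that each $f_j$ is smooth with compact support in $(0,1)\times[0,1]$, and the two shifted traces agree on every cut.
\end{definition}

For small real $\theta$, consider the open set
\[
\Omega_\theta=\{0\}\cup\bigcup_j\Pi_j\psi_j^\theta(R_j).
\]
It contains a fixed disc $D_{r_1}$. Put $\sigma=qe^{-\theta}$, and associate with a function $F$ on $\Omega_\theta$ the family
\begin{equation}\label{eq:corr}
f_j=(e^{-i\sigma h}F)\circ\Pi_j\circ\psi_j^\theta .
\end{equation}
We have $\sigma(\psi_j^\theta)^*A_j=qA_j$. Therefore the sesquilinear form of $H_\sigma$ becomes
\begin{equation}\label{eq:Q}
Q_\theta(f,f')=\sum_j\int_{R_j}\sum_{k,l=0}^2g_{j,\theta}^{kl}\,\nabla_kf_j\,\overline{\nabla_lf_j'}\dm,
\end{equation}
where the coefficients do not depend on $q$.

To describe these coefficients, recall that the Dirichlet integral is conformally invariant, and that
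\[
\frac{|dz|^2}{r^2}=\Big(\nu\frac{dx}{x}\Big)^2+\Big(\ell_j\,dy+x(\gamma_{j-1}'+y\ell_j')\frac{dx}{x}\Big)^2 .
\]
So the matrix $g_{j,0}$ is admissible and uniformly positive definite. By Lemmas~\ref{l:tame} and~\ref{l:flow}, $g_{j,\theta}$ extends holomorphically to $|\theta|<\theta_0$, is uniformly admissible for $x_0\le1$, and equals $g_{j,0}+O(\theta)$. After decreasing $\theta_0$,
\begin{equation}\label{eq:coer}
\Re Q_\theta(f,f)\ge cE(f),\qquad|Q_\theta(f,f')|\le CE(f)^{1/2}E(f')^{1/2}\qquad(|\theta|<\theta_0).
\end{equation}

The function $F$ is continuous across the cuts exactly when the shifted traces of \eqref{eq:corr} agree for $\s=(\theta,\dots,\theta)$. Since a point has zero capacity, \eqref{eq:corr} identifies $H^1_0(\Omega_\theta)$ with $\mathcal H_{(\theta,\dots,\theta)}$. From now on we let $\theta$ and $\s$ vary independently.

\begin{lemma}\label{l:hardy}
Uniformly for small $\s$, every $f\in\mathcal H_\s$ satisfies
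\[
\sum_j\int_{R_j}\frac{\min(1,qx^M)^2}{(1-x)^2}\,|f_j|^2\dm\le CE(f).
\]
\end{lemma}

\begin{proof}
On $x>\frac12$ this is Hardy's inequality for $|f_j|$ in the variable $x$. It remains to prove the estimate without the factor $(1-x)^{-2}$.

Consider first a box $\mathcal B=\{-l-1\le\log x\le-l,\ \frac13\le y\le\frac23\}$ in $R_1$, where $l\ge0$ is an integer. Use the coordinates $(\log x,y)$ and put $\lambda=qe^{-Ml}$. For $\mathsf p,\mathsf p'\in\mathcal B$, let $\Gamma$ be the boundary of the coordinate rectangle with opposite vertices $\mathsf p,\mathsf p'$. Let $\mathsf f$ be the flux of $q\Pi_1^*\beta$ through this rectangle. Parallel transport around $\Gamma$ gives
\[
|e^{i\mathsf f}-1|\,|f_1(\mathsf p)|\le\int_\Gamma|\nabla f_1| .
\]
When $|\log(x'/x)|\ge\frac14$, the flux is monotone in $y'$ with derivative comparable to $\lambda$. Hence $\int_{\mathcal B}|e^{i\mathsf f}-1|^2d\mathsf p'\ge c\min(1,\lambda)^2$. Squaring, and integrating in $\mathsf p$ and $\mathsf p'$, we obtain
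\[
\min(1,\lambda)^2\int_{\mathcal B}|f_1|^2\le C\int_{\mathcal B}|\nabla f_1|^2 .
\]
Summing over $l$ proves the estimate on the middle third of $R_1$.

Any other point is joined to this middle third by a bounded number of segments $x=\mathrm{const}$, linked by the gluing maps. These maps change $x$ and $dx/x$ by bounded factors. Along the segments we have $|\p_y|f_j||\le|\nabla_{\p_y}f_j|$. Since the $\ell_j$ are bounded, we also have $\sum_j\int|\nabla_{\p_y}f_j|^2\frac{dx}{x}dy\le CE(f)$. Integration along the segments concludes the proof.
\end{proof}

\subsection{A one-dimensional estimate}
Let $D=-i\p_\rho$ on $\R$, and let $\|\cdot\|$ be the $L^2(\R)$ norm. Define an entire function $\Theta$ by
\[
\Theta(0)=0,\qquad\Theta'(\xi)=-\frac1{\sqrt\pi}\int_\xi^{\infty}e^{-\eta^2}d\eta .
\]
It is real on $\R$, and on every horizontal strip it satisfies
\begin{equation}\label{eq:Theta}
\Theta(-\xi)=\Theta(\xi)+\xi,\qquad|\Theta'(\xi)|+\Big|\frac{\Theta(\xi)}{\xi}\Big|\le\frac{C}{1+(\Re\xi)_+}.
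\end{equation}
For real $s$, let $U_s=e^{is\Theta(D)}$. The identity $e^{k\rho}U_se^{-k\rho}=e^{is\Theta(D+ik)}$ shows that $U_s$ preserves the smooth functions whose derivatives all decay faster than any exponential.

A \emph{weight} is a positive function $W$ on $\R$ such that $\log W$ is Lipschitz. We write $f\in\mathcal A(W)$ if $f$ extends holomorphically to a strip $|\Im\rho|<\delta$, with $|f(\rho)|\le CW(\Re\rho)$. The constants in the next lemma depend only on $\delta$, $C$ and the Lipschitz constants. In particular, they do not depend on the size of $a$.

\begin{lemma}\label{l:1d}
Let $W,W',a$ be weights with $a\in\mathcal A(a)$, and let $f\in\mathcal A(W')$. The operators $f_s=U_{-s}fU_s$ and $a_s=U_{-s}aU_s$ extend holomorphically to a disc $|s|<s_1$. There, for $u\in C_c^\infty(\R)$,
\begin{align}
\|Wf_su\|&\le C\|WW'u\|,\label{eq:1da}\\
\|W(D-a_s)u\|+\|W\Theta(D)u\|&\le C\big(\|W(D-a)u\|+\|W\min(1,a)\,u\|\big).\label{eq:1db}
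\end{align}
\end{lemma}

\begin{proof}
Let $I_l=[l-1,l+1]$ for $l\in\mathbb Z$. Fix $k_0$ much larger than the Lipschitz constants. For $u$ supported in $I_l$, put
\[
[u]_l=\sum_\pm\big\|(1+D_+)^{-1}\big(e^{\pm k_0(\rho-l)}u\big)\big\| .
\]
Note that $[u]_l\le C\|u\|$.

\smallskip\noindent
{\bf Claim (i).} For $u$ supported in $I_l$, and for $m(\xi)=\Theta(\xi)/\xi$, we have
\[
\|(f_s-f)u\|_{L^2(I_n)}\le CW'(l)\,e^{-k_0|n-l|/2}[u]_l,\qquad\|m(D)u\|_{L^2(I_n)}\le Ce^{-k_0|n-l|}[u]_l .
\]

The second bound follows from \eqref{eq:Theta} by conjugating $m(D)$ with $e^{\pm k_0(\rho-l)}$. For the first, write $f=\int f^\varsigma d\varsigma$, where $f^\varsigma=\pi^{-1/2}e^{-(\rho-\varsigma)^2}f$. Let $k,k'\in\{\pm k_0\}$ and $F=e^{(k+k')(\rho-\varsigma)}f^\varsigma$. In the Fourier variables, the operator
\[
e^{k(\rho-\varsigma)}\big(U_{-s}f^\varsigma U_s-f^\varsigma\big)e^{k'(\rho-\varsigma)}
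\]
has the kernel
\[
\frac1{2\pi}\,\widehat F(\xi-\xi')\Big(e^{is(\Theta(\xi'-ik')-\Theta(\xi+ik))}-1\Big).
\]
Shifting the contour gives $|\widehat F(\xi)|\le CW'(\varsigma)e^{-\delta|\xi|/2}$. By \eqref{eq:Theta}, the difference $\Theta(\xi'-ik')-\Theta(\xi+ik)$ is bounded by both
\[
C(1+|\xi-\xi'|)\qquad\text{and}\qquad C\,\frac{(1+|\xi-\xi'|)^2}{1+\xi'_+}.
\]
So, for small complex $s$, the kernel is holomorphic in $s$ and is bounded by
\[
CW'(\varsigma)\,\frac{e^{-\delta|\xi-\xi'|/4}}{1+\xi'_+}.
\]
This defines the holomorphic extension. Give $k$ the sign of $n-\varsigma$ and $k'$ the sign of $l-\varsigma$. Young's inequality then yields
\[
\|(U_{-s}f^\varsigma U_s-f^\varsigma)u\|_{L^2(I_n)}\le CW'(\varsigma)\,e^{-k_0|n-\varsigma|-k_0|l-\varsigma|}[u]_l .
\]
Integration in $\varsigma$ proves Claim (i).

\smallskip\noindent
{\bf Claim (ii).} For $u$ supported in $I_l$, we have
\[
a(l)\,[u]_l+[au]_l\le C\min(1,a(l))\big(\|(D-a)u\|+\|u\|\big).
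\]

Put $\lambda=a(l)$. The claim is trivial if $\lambda\le1$, so let $\lambda>1$. The quantity $\|(D-a)u\|+\|u\|$ changes by a bounded factor when $u$ is multiplied by $e^{\pm k_0(\rho-l)}$ or by $a/\lambda$. Thus it suffices to prove
\begin{equation}\label{eq:ell}
\lambda\|(1+D_+)^{-1}u\|\le C\big(\|(D-a)u\|+\|u\|\big).
\end{equation}
Modify $a$ outside $I_l$ so that $a\ge2c\lambda$ and $|a'|\le C\lambda$ on $\R$. Let $\eta$ be a smooth function, equal to $1$ on $(-\infty,c/2]$ and to $0$ on $[c,\infty)$, and set $v=\eta(D/\lambda)u$. Then
\[
c\lambda\|v\|^2\le\langle(a-D)v,v\rangle .
\]
The commutator $[a,\eta(D/\lambda)]$ has norm at most $C\|a'\|_\infty/\lambda\le C$, because $\eta'$ has an integrable Fourier transform. Hence $\lambda\|v\|$ is bounded by the right-hand side of \eqref{eq:ell}. On the support of $1-\eta(\cdot/\lambda)$ we have $(1+\xi_+)^{-1}\le C/\lambda$. This proves \eqref{eq:ell} and Claim (ii).

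\smallskip
Now decompose $u$ by a translation invariant smooth partition of unity subordinate to the intervals $I_l$, and sum using Schur's test. Claim (i) gives \eqref{eq:1da}. Claim (i) with $f=a$, together with Claim (ii), bounds $\|W(a_s-a)u\|$ by the right-hand side of \eqref{eq:1db}. The two claims also give the bound for $\Theta(D)u=m(D)(D-a)u+m(D)(au)$.
\end{proof}

\subsection{Slips are analytic perturbations}
Let $F,F'$ be $L^2$ functions supported in a compact set $\mathcal K\subset(0,1)\times[\frac13,\frac23]\subset R_1$. By Lemma~\ref{l:hardy} and \eqref{eq:coer}, there is a unique $f\in\mathcal H_\s$ such that
\[
Q_\theta(f,f')=\int F\,\overline{f_1'}\,dx\,dy\qquad\text{for all }f'\in\mathcal H_\s .
\]
We set $\mathcal M(\theta,\s)=\int f_1\overline{F'}\,dx\,dy$.

\begin{proposition}\label{p:slip}
The function $\mathcal M$ extends holomorphically to a complex neighborhood of $(\theta,\s)=0$ which is independent of $q$, $\mathcal K$, $F$ and $F'$. There it satisfies $|\mathcal M|\le C_{\mathcal K}\|F\|_{L^2}\|F'\|_{L^2}$.
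\end{proposition}

\begin{proof}
By Lemma~\ref{l:bern}, it suffices to continue $\mathcal M$ in one variable at a time, to a disc of fixed radius around any small real point $(\theta,\s)$. For the variable $\theta$ this follows from \eqref{eq:coer} and the Lax--Milgram lemma. We treat a slip $s_m^+$ at a special direction $\varphi_*$; the case of $s_m^-$ is the same.

Let $\Sigma$ be the strip formed by the thin regions at $\varphi_*$ and by the adjacent quarters of the wide regions on its two sides. Call a piece of $\Sigma$ \emph{upper} if its band is greater than $m$, and \emph{lower} otherwise.

\smallskip\noindent
{\bf Step 1: coordinates.} On the regions of the band $m$, define $\rho\in\R$ by $x=\phi_m^\rho(\frac12)$. Transport $\rho$ successively to the other bands by the gluing maps. This is consistent: the gluing map between two consecutive bands is the same at every cut, and the gluing map between two regions of the same band is the identity. We also place the $y$-intervals of the pieces end to end.

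In these coordinates, the elements of $\mathcal H_\s$ are continuous across the cuts of $\Sigma$. Replacing $s_m^+$ by $s_m^++s$ changes the condition only on the cuts between a lower and an upper piece, where it becomes
\begin{equation}\label{eq:slip}
f_{\mathrm{upper}}(\rho)=f_{\mathrm{lower}}(\rho-s).
\end{equation}

The gluing maps are analytic diffeomorphisms of $[0,1]$, with uniform bounds. Hence, on each piece, $x(\rho)$ is holomorphic in a fixed strip, and $|x(\rho+i\eta)-x(\rho)|\le C|\eta|\,x(\rho)(1-x(\rho))$. The function $\varkappa=x'(\rho)/x(\rho)$ is a weight comparable to $1-x$, and $\varkappa\in\mathcal A(\varkappa)$. For each fixed $y$, admissible functions become elements of $\mathcal A(1)$, and tame functions become weights $W$ with $W\in\mathcal A(W)$. All these bounds are uniform in $y$.

\smallskip\noindent
{\bf Step 2: gauge.} We remove the $dy$ component of $qA_j$ on $\Sigma$ by integrating it in $y$, starting from a cut of level $\lambda_m$. The new potential is $-\tilde a\,d\rho$, where $\tilde a$ is continuous on $\Sigma$, vanishes on the initial cut, and satisfies $\p_y\tilde a=\pm q\varkappa b_j$, with the sign of $b$.

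The increment of $\tilde a$ across a thin region is $\pm q\varkappa S_j$, and $\varkappa S_j$ depends only on the band. Therefore $\tilde a$ vanishes on \emph{all} the cuts of level $\lambda_m$. It is positive inside the upper pieces and negative inside the lower ones.

Moreover, $a=|\tilde a|$ is a sum of terms $q\varkappa S_{j'}$ coming from whole bands, and of one term $q\varkappa S_jt_j$ or $q\varkappa S_j(1-t_j)$ coming from the current region. By Lemma~\ref{l:tame}, $a(\cdot,y)$ is a weight with $a\in\mathcal A(a)$, uniformly in $y$ and $q$. It satisfies $a\le Cqx^M$.

On the cuts of level $\lambda_m$, both potentials have zero tangential part. So the gauge function is constant on each of them, and the constant is zero, as one sees by letting $\rho\to-\infty$. Condition \eqref{eq:slip} is thus unchanged.

Set
\[
W_1=(\ell_j/\varkappa)^{1/2},\qquad W_2=W_1^{-1},\qquad W_0=q(V_j\ell_j\varkappa)^{1/2},
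\]
and
\[
T_0=1,\qquad T_1=i(D\pm a),\qquad T_2=\p_y .
\]
Here and below, the upper sign refers to the upper pieces. The contribution of $\Sigma$ to $E(f)$ is $\int\sum_k\|W_kT_kf\|^2dy$. Its contribution to $Q_\theta$ is
\[
\int\sum_{k,l}\langle c^{kl}T_kf,T_lf'\rangle\,dy,\qquad c^{kl}\in\mathcal A(W_kW_l).
\]
Since $W_1^2\,d\rho\,dy=\varkappa^{-2}d\mathfrak m$, Lemma~\ref{l:hardy} gives
\begin{equation}\label{eq:err}
\int\|W_1\min(1,a)f\|^2dy\le CE(f).
\end{equation}

\smallskip\noindent
{\bf Step 3: conjugation.} Let $\chi(y)\in[0,1]$ be smooth, equal to $1$ on a neighborhood of the thin regions, and equal to $0$ near the two ends of $\Sigma$. For real $s$, define in the new gauge
\[
\mathcal U_sf=e^{-is\chi(y)\Theta(\mp D)}f\quad\text{on }\Sigma,\qquad\mathcal U_sf=f\quad\text{elsewhere}.
\]
By \eqref{eq:Theta}, $e^{-is\Theta(-D)}=e^{-isD}e^{-is\Theta(D)}$. So $\mathcal U_s$ turns continuity into condition \eqref{eq:slip}, and it preserves the gluing conditions on the other cuts. It acts as the identity on $\mathcal K$.

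For fixed $y$, write $c_s$ for the operator $\mathcal U_{-s}\,c\,\mathcal U_s$. Then the contribution of $\Sigma$ to $Q_\theta(\mathcal U_sf,\mathcal U_sf')$ is
\begin{equation}\label{eq:Qs}
\int\sum_{k,l}\big\langle c^{kl}_s\,T_k(s)f,\,T_l(\bar s)f'\big\rangle\,dy,
\end{equation}
where
\[
T_0(s)=1,\qquad T_1(s)=i(D\pm a_s),\qquad T_2(s)=\p_y-is\chi'(y)\Theta(\mp D).
\]

We apply Lemma~\ref{l:1d} for each $y$, directly on the lower pieces and after the reflection $\rho\mapsto-\rho$ on the upper ones. By \eqref{eq:1da}, $\|W_l^{-1}c^{kl}_su\|\le C\|W_ku\|$. The support of $\chi'$ lies in wide regions, where $W_2\le CW_1$. Hence \eqref{eq:1db} and \eqref{eq:err} give
\[
\int\sum_k\|W_kT_k(s)f\|^2dy\le CE(f)
\]
for complex $s$ in a fixed disc. Thus $Q_\theta(\mathcal U_s\,\cdot\,,\mathcal U_s\,\cdot\,)$ extends to a holomorphic family of uniformly bounded forms on $\mathcal H_\s$. At $s=0$ it is $Q_\theta$. By Cauchy's estimates, it is uniformly coercive on a smaller fixed disc.

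Finally, let $s$ be real and let $\s'$ be obtained from $\s$ by adding $s$ to $s_m^+$. If $f$ is one of the smooth families defining $\mathcal H_\s$, then $\mathcal U_sf$ decays faster than any exponential in $\rho$, so it belongs to $\mathcal H_{\s'}$ by truncation. The estimates above show that $\mathcal U_s:\mathcal H_\s\to\mathcal H_{\s'}$ is bounded. They apply equally to its inverse $\mathcal U_{-s}$, because Lemma~\ref{l:hardy} holds for $\s'$. Therefore $\mathcal M(\theta,\s')$ can be computed on $\mathcal H_\s$, with the conjugated form and the same $F,F'$. The Lax--Milgram lemma gives the required continuation and bound.
\end{proof}

\subsection{The Green function}
We now return to the original coordinates, and we allow $\beta\equiv0$.

\begin{proposition}\label{p:green}
There exist $c_0,r_1,C>0$ and a ball $\mathcal O\subset D_1\times D_1$ with the following property. For $q\ge1$ and real $\sigma$ with $|\sigma-q|<2c_0q$, there is a Dirichlet Green function $G_{q,\sigma}$ of $H_\sigma$, on a domain containing $D_{r_1}$, such that:
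\begin{itemize}
\item[(a)] $G_{q,\sigma}(z,z')$ satisfies \eqref{eq:dia}, and is continuous in $(\sigma,z,z')$ for distinct $z,z'\in D_{r_1}$;
\item[(b)] for every small $\eps>0$ and every $(z,z')\in\eps\mathcal O$, the function $\sigma\mapsto G_{q,\sigma}(z,z')$ extends holomorphically to the disc $|\sigma-q|<2c_0q$, where it is bounded by $C_\eps e^{C\eps q}$.
\end{itemize}
\end{proposition}

It is essential that $c_0$ and $C$ do not depend on $\eps$.

\begin{proof}
If $\beta\equiv0$, choose the gauge $A=0$ and a fixed disc as the domain. For $\Re\sigma^2>0$, the Green function of $H_0+\sigma^2V$ is holomorphic in $\sigma$, and it is dominated by that of $H_0$ by Kato's inequality. This proves the statement in this case.

If $\beta\not\equiv0$, set $G_{q,\sigma}=G^{\Omega_\theta}_\sigma$, where $\sigma=qe^{-\theta}$. Choose distinct points $\zeta_0,\zeta_0'\in D_1\setminus\{0\}$ on the ray of argument $\gamma_0(0)+\frac12\ell_1(0)$. Let $\Lambda=(\Pi_1)_*\Lambda_1$, and let $\Psi^\theta$ be its flow. For small $\eps$, the map $\zeta\mapsto\Pi_1^{-1}(\eps\zeta)$ sends fixed small complex neighborhoods of $\zeta_0$ and $\zeta_0'$ into polydiscs \eqref{eq:poly} with $y_0$ close to $\frac12$. Hence the rescaled flow $\eps^{-1}\Psi^\theta(\eps\zeta)$ is holomorphic in $(\theta,\zeta)$ and equals $\zeta+O(\theta)$, uniformly in $\eps$. For real $(\theta,\zeta,\zeta')$ near $(0,\zeta_0,\zeta_0')$, put
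\[
\widetilde G(\theta,\zeta,\zeta')=G_{q,qe^{-\theta}}\big(\Psi^\theta(\eps\zeta),\Psi^\theta(\eps\zeta')\big).
\]

\smallskip\noindent
{\bf Continuation in $\theta$.} By \eqref{eq:corr}, the solution operator of the glued problem with $\s=(\theta,\dots,\theta)$ has the kernel
\[
e^{-i\sigma h(\Psi^\theta(\eps\zeta))}\,\widetilde G(\theta,\zeta,\zeta')\,e^{i\sigma h(\Psi^\theta(\eps\zeta'))}.
\]
By Proposition~\ref{p:slip}, this kernel extends holomorphically to a fixed disc in $\theta$, as the kernel of an operator on $L^2$ of norm at most $C_\eps$.

For real $\theta$ and away from the diagonal, the kernel satisfies the equation associated with \eqref{eq:Q} in the first variable, and the transposed equation in the second. By the identity theorem, it does so for complex $\theta$ as well. The sum of these two equations is elliptic. Its principal part is independent of $q$, and its other coefficients are $O(q^2)$ in every $C^k$ norm, for fixed $\eps$. Interior estimates show that the kernel is holomorphic in $\theta$ at each point, with a bound $C_\eps q^{C}$.

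Since $A_1(\Lambda_1)=0$, we have $\frac{d}{d\theta}\,h\circ\Psi^\theta=A(\Lambda)\circ\Psi^\theta$. So the two phases are holomorphic in $\theta$ and are $O(\eps q)$. Thus $\widetilde G$ extends to a fixed disc in $\theta$, with a bound $C_\eps e^{C\eps q}$.

\smallskip\noindent
{\bf Continuation in $(\zeta,\zeta')$.} For real $\theta$, apply (R3) to \eqref{eq:E} on a ball of radius $c\eps$ centered at $(\eps\zeta_0,\eps\zeta_0',0,0)$. This ball does not meet the diagonal. By \eqref{eq:dia}, $\widetilde G$ extends to a fixed complex neighborhood of $(\zeta_0,\zeta_0')$, again with a bound $C_\eps e^{C\eps q}$.

\smallskip
By Lemma~\ref{l:bern}, $\widetilde G$ is jointly holomorphic, with a bound of the same form, on a neighborhood of $(0,\zeta_0,\zeta_0')$ that is independent of $\eps$ and $q$. Composing with the inverse rescaled flow gives (b), for a small ball $\mathcal O$ centered at $(\zeta_0,\zeta_0')$.

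It remains to check the continuity in (a). By \eqref{eq:dia} and (R3), the functions $G_{q,\sigma}$ form a normal family of analytic functions on the connected set $\{z\ne z'\}\subset D_{r_1}\times D_{r_1}$. By (b), they depend continuously on $\sigma$ on an open subset. Hence they do so everywhere.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{A microlocal parametrix}
For $w\in\C$, define
\[
K_q(z,z',w)=\int_{|\sigma-q|\le c_0q}e^{-i\sigma w-(\sigma-q)^2/2q}\,G_{q,\sigma}(z,z')\,d\sigma .
\]
Let $k_q(w)$ be the same integral without the factor $G_{q,\sigma}$. We may assume $c_0\le\frac12$.

\begin{lemma}\label{l:small}
Let $T>0$. For every sufficiently small $\eps>0$ there are $c,C>0$ such that
\[
\|K_q(\cdot,\cdot,w_0)\|_{L^2(D_\eps\times D_\eps)}\le Ce^{-cq}\qquad\text{for }q\ge1,\ w_0\in\R,\ T\le|w_0|\le4T .
\]
\end{lemma}

\begin{proof}
Let $(z,z')\in\eps\mathcal O$ and $\eta=\min(T,c_0/2)$. By Proposition~\ref{p:green}, we may replace the segment of integration by the other three sides of the rectangle whose far side lies on $\Im\sigma=-\eta q\operatorname{sgn}w_0$. For $w=w_0$, the exponential is at most $e^{-\eta Tq/2}$ on the far side, and at most $e^{-3c_0^2q/8}$ on the two others. Hence there is $c_T>0$, independent of $\eps$, such that
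\begin{equation}\label{eq:small}
|k_q(w)|+|K_q(z,z',w)|\le C_\eps e^{-c_Tq+C\eps q}\qquad\text{for }(z,z')\in\eps\mathcal O,\ |w-w_0|\le4\eps .
\end{equation}

Let $B_r\subset\R^6$ be the ball of radius $r$ centered at $(0,0,w_0,0)$, and put $U(z,z',w,\tau)=K_q(z,z',w+i\tau)$. By \eqref{eq:dia} and \eqref{eq:E},
\[
\|U\|_{L^2(B_{4\eps})}\le C_\eps e^{C\eps q},\qquad\mathcal EU=-2\,\delta(z-z')\,k_q(w+i\tau).
\]
Functions in $H^2(B_{4\eps})$ have traces on the diagonal, which has codimension two. So the source is a functional on $H^2(B_{4\eps})$, of norm at most $C_\eps e^{-c_Tq+C\eps q}$. By duality with the Dirichlet problem for $\mathcal E$, there is a solution $U_0$ of the same equation whose $L^2(B_{4\eps})$ norm obeys a bound of the same form.

Apply (R4) to $U-U_0$, with $B=B_{4\eps}$, with $B'=B_{3\eps}$, and with $B''$ a ball of radius $c\eps$ on which \eqref{eq:small} holds. We obtain
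\[
\|U\|_{L^2(B_{3\eps})}\le C_\eps e^{-\alpha c_Tq+C'\eps q},
\]
where $\alpha$ and $C'$ are independent of $\eps$. The exponent is negative for small $\eps$. The mean value property in $w+i\tau$ then gives the statement.
\end{proof}

\subsection{Proof of Theorem~\ref{t:fiber}}
By invariance in $w$, it suffices to prove that $u$ is analytic at $(0,0)$, assuming that this point is in $U$. The Cauchy--Kovalevskaya theorem provides a local analytic solution of the equation. After subtracting it, we may assume that $Lu=0$ near $\lift{D_T}\times[-3T,3T]$ for some $T>0$. By H\"ormander's theorem $u$ is smooth there, and by assumption it is analytic for $z\ne0$.

Fix $\eps<\min(T,r_1)$ as in Lemma~\ref{l:small}, and let $\chi\in C_c^\infty(D_\eps)$ be equal to $1$ on a disc $D_r$. For large $q$, let $n=\lfloor\delta q\rfloor$, with $\delta>0$ small. Choose Ehrenpreis cutoffs $\chi_q\in C_c^\infty(-3T,3T)$, equal to $1$ on $[-2T,2T]$, with $|\chi_q^{(k)}|\le(Cn)^k$ for $k\le n$; see \cite[Section~1.4]{Ho}. The function $v=\chi_q(w)\chi(z)u$ satisfies
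\[
Lv=F_1+F_2,\qquad F_1=\chi_q\,[L,\chi]u,\qquad F_2=[L,\chi_q](\chi u).
\]

Write $\hat v(z,\sigma)=\int e^{i\sigma w}v\,dw$. Then $\widehat{Lv}=-H_\sigma\hat v$, and therefore
\[
\hat v(z,\sigma)=-\int G_{q,\sigma}(z,z')\,\big(\hat F_1+\hat F_2\big)(z',\sigma)\,dz' .
\]
Multiply this identity by $e^{-i\sigma w-(\sigma-q)^2/2q}$, with $|w|\le T$, and integrate over $|\sigma-q|\le c_0q$. The left-hand side becomes $\int k_q(w-w')v(z,w')\,dw'$. We estimate the two terms on the right.

The function $[L,\chi]u$ is supported away from $z=0$, so it is uniformly analytic in $w$. Hence $|\p_w^nF_1|\le(C'n)^n$. If $\delta$ is small, this gives $|\hat F_1|\le Ce^{-cq}$ for $\sigma\ge q/2$. By \eqref{eq:dia}, the contribution of $F_1$ is exponentially small.

The contribution of $F_2$ is $-\iint K_q(z,z',w-w')F_2(z',w')\,dz'dw'$. The function $F_2$ is $O(q^2)$ and is supported in $D_\eps\times\{2T\le|w'|\le3T\}$. By Lemma~\ref{l:small}, this contribution is exponentially small in $L^2(D_\eps)$.

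For real $w$ we have $k_q(w)=\sqrt{2\pi q}\,e^{-iqw-qw^2/2}+O(e^{-cq})$. We conclude that, uniformly for $|w|\le T$,
\[
\Big\|\int_{-2T}^{2T}e^{iqw'-q(w-w')^2/2}\,u(\cdot,w')\,dw'\Big\|_{L^2(D_r)}\le Ce^{-cq}.
\]
Since $L$ is real, the same estimate holds for $\bar u$. Integrating against Gaussian wave packets in $z$, we see that the FBI transform of $u$ decays exponentially near the covectors $\pm dw$ at the origin. As $A(0)=0$, every characteristic covector at the origin is a multiple of $dw$. By (R5), $u$ is analytic at the origin.\qed

\subsection{Proof of Theorem~\ref{t:main}}
The analytic set $\mathcal Z$ is either discrete or contains an analytic arc. In the first case, every horizontal curve in $\mathcal Z\times\R$ is constant. In the second case, a horizontal lift of the arc is a non-constant abnormal curve. This proves (b) $\Leftrightarrow$ (c). The implication (a) $\Rightarrow$ (c) is (R2).

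Assume (b), and let $\Delta u$ be analytic on an open set $U$. By (R1), $u$ is analytic in $U\setminus(\mathcal Z\times\R)$. Since $\mathcal Z$ is discrete, Theorem~\ref{t:fiber} with $V=0$ applies near each point of $U\cap(\mathcal Z\times\R)$. Hence $u$ is analytic in $U$.\qed

\subsection{Proof of Corollary~\ref{c:treves}}
Write covectors as $(\zeta,\sigma)\in T^*N\times\R$. Completing the square in $\zeta$, the principal symbol of $\sum_jZ_j^*Z_j$ takes the form
\[
|\zeta+\sigma A|_g^2+V\sigma^2,
\]
where $g$ and $A$ are analytic and $V$ is a sum of squares of analytic functions. A real, formally self-adjoint operator of second order that annihilates constants is determined by its principal symbol. Thus $-\sum_jZ_j^*Z_j=\Delta+V\p_w^2$.

Suppose $V\not\equiv0$. An arc in $\{V=0\}$ would produce a three-dimensional stratum, which cannot be symplectic. So the zeros of $V$ are isolated. The operator is elliptic outside the fibers over these zeros, and Theorem~\ref{t:fiber} applies.

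Suppose $V\equiv0$. Then $\beta\not\equiv0$ by the bracket condition. An arc in $\mathcal Z$ would again produce a three-dimensional stratum. So Theorem~\ref{t:main} applies.\qed

\section{Examples and final remarks}\label{s:ex}

We first give a field for which the cuts are needed.

\begin{example}[Three tangent valleys]\label{ex:valleys}
On $\R^2$, let $\beta=B\,dz_1\wedge dz_2$ with
\[
B=\big(z_2^2+z_1^{20}\big)\big((z_2-z_1^2)^2+z_1^{20}\big)\big((z_2+z_1^3)^2+z_1^{20}\big).
\]
The only zero is the origin, over which the lifted distribution has step $8$. By Theorem~\ref{t:main}, the sub-Laplacian is analytic hypoelliptic for every analytic metric. If the three terms $z_1^{20}$ are deleted, it is not.

The field almost vanishes along the curves $z_2=z_1^2$, $z_2=0$ and $z_2=-z_1^3$. The fluxes through the two cusps between them, up to the abscissa $z_1>0$, have orders $z_1^{15}$ and $z_1^{20}$. Consider a bounded Liouville field tangent to the three curves. By Stokes' theorem, the $B$-weighted averages of its first component across the two cusps are asymptotic to $z_1/15$ and $z_1/20$. The cusps have width $O(z_1^2)$, so such a field cannot be Lipschitz.
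\end{example}

The next example uses Theorem~\ref{t:fiber} for a field that changes sign.

\begin{example}[A perturbation of the Martinet operator]
For every integer $k\ge1$, the operator
\[
\p_{z_1}^2+\big(\p_{z_2}+z_1^2\p_w\big)^2+\big(z_1^2+z_2^2\big)^k\p_w^2
\]
is elliptic outside the fiber over the origin, and is therefore analytic hypoelliptic. Without the last term it is the Martinet sub-Laplacian, which is not.
\end{example}

\begin{remark}
The proof uses the invariance under $\p_w$ and the fact that the base is a surface. It makes no claim about structures without a transversal symmetry, or about the four-dimensional lifts of \cite{BBF}. For fields with non-isolated zeros, Theorem~\ref{t:fiber} shows that every analytic singularity is a limit of singularities lying on other fibers. It is natural to ask whether every analytic singularity lies on a non-constant abnormal curve made of singular points, also over the singular points of $\mathcal Z$. We leave this question open.
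\end{remark}

\end{document}
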